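# The continuum limit of the Ablowitz–Ladik system with white noise data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the continuum limit of the focusing and defocusing Ablowitz–Ladik systems for random data that excite all frequencies equally. The phases are independent and uniform, and the amplitudes are i.i.d. with a law that need not be invariant. In spin variables, each carrier frequency has its own limit, which is a deterministic evolution of white noise on the line. This evolution is the complex modified Korteweg–de Vries flow at the two inflection points of the dispersion relation, and the cubic Schrödinger flow at every other frequency. The limits are mutually independent and do not depend on the law of the amplitudes. For the invariant discrete white noise, the fields themselves converge modulo a constant phase.

The proof combines a maximum principle in the spectral parameter with a Liouville theorem.

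## 1. Introduction

The Ablowitz–Ladik system [1]
$$i\partial_\tau u_n=-(u_{n-1}-2u_n+u_{n+1})+u_nv_n(u_{n-1}+u_{n+1}),\qquad v_n=\sigma\bar u_n,\tag{AL}$$
is an integrable lattice model, defocusing when $\sigma=1$ and focusing when $\sigma=-1$. Its dispersion relation is $2-2\cos\theta$. Killip, Ouyang, Visan, and Wu showed in [15] that $L^2$ data concentrated near $\theta=0$ and $\theta=\pi$ lead in the continuum limit to equations of the form
$$i\partial_tq=-\partial_x^2q+2\sigma|q|^2q.\tag{NLS}$$
In [16] they showed that $H^1$ data concentrated near an inflection point lead instead to
$$\partial_tq=-\partial_x^3q+6\sigma|q|^2\partial_xq.\tag{mKdV}$$

The problem behind these papers, posed in [4] and again in [16], is to find the continuum limit when the data are a discrete white noise. Its purpose is to construct the dynamics of (NLS) with white noise data, and of the Landau–Lifshitz model in its Gibbs state. This is the problem treated here.

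Let $w_n\ge0$ be i.i.d., with $\mathbb Ew_n=1$ and $\mathbb Ee^{cw_n}<\infty$ for some $c>0$. Let $\vartheta_n$ be uniform phases, independent of each other and of the $w_n$. We take
$$u_n(0)=\big[\sigma(1-e^{-\sigma hw_n})\big]^{1/2}e^{i\vartheta_n},\qquad n\in\mathbb Z/N\mathbb Z,\qquad h^{-5}\le N\le e^{1/\sqrt h}.\tag{1.1}$$
Thus $|u_n(0)|^2\approx hw_n$. With $\rho_n^2=1-u_nv_n$, the mass $\sum|\log\rho_n^2|$ is conserved, so the solution is global. The period disappears in the limit.

If $w_n$ is exponential, the law (1.1) is invariant, because (AL) preserves both the mass and the volume $\prod\rho_n^{-2}d^2u_n$. For $\sigma=-1$ this is the white noise measure of [4]. In general, for example when $w_n\equiv1$, there is no invariance to rely on.

Fix a carrier frequency $\theta$. The appropriate time scale and moving frame are
$$\tau=\begin{cases}h^{-2}t/\cos\theta,&\cos\theta\ne0,\\ 3h^{-3}t\sin\theta,&\cos\theta=0,\end{cases}\qquad c_h=2e^{-\sigma h}\sin\theta,\qquad n(t,x)=\lfloor c_h\tau\rfloor+\lfloor x/h\rfloor.\tag{1.2}$$
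The factor $e^{-\sigma h}$ records the effect of all other frequencies on the group velocity. The envelope of the carrier wave is
$$\phi^h_\theta(t)=\sum_{k\in\mathbb Z}e^{-i(k+\frac12)\theta}\,u_{n(t,0)+k}(\tau)\,\delta_{hk}.$$

We will observe this envelope through its Hasimoto transform [9, 12, 22]. Let $\sigma_3=\operatorname{diag}(1,-1)$ and $z=e^{i\zeta/2}$. Then (AL) is the compatibility condition for
$$G_{n+1}=L_nG_n,\qquad\partial_\tau G_n=M_nG_n,\qquad G_0(0;\zeta)=I,$$
where
$$L_n=\frac1{\rho_n}\begin{pmatrix}z&u_n\\v_n&z^{-1}\end{pmatrix},\qquad M_n=i\big[\cos\zeta-1-\operatorname{Re}(u_nv_{n-1})\big]\sigma_3+i\begin{pmatrix}0&zu_n-z^{-1}u_{n-1}\\zv_{n-1}-z^{-1}v_n&0\end{pmatrix}.$$
For real $\zeta$, the holonomy $G_n(\tau;\zeta)$ lies in the group $\mathcal G$, which is $SU(1,1)$ if $\sigma=1$ and $SU(2)$ if $\sigma=-1$. The *spin field* at frequency $\theta$ is
$$S^h_\theta(t,x)=G_n(\tau;\theta)^{-1}\sigma_3G_n(\tau;\theta),\qquad n=n(t,x).$$
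It takes values in $\mathcal M=\{F^{-1}\sigma_3F:F\in\mathcal G\}$, which is the hyperbolic plane or the sphere. In the continuum, the Hasimoto transform is
$$\mathcal Hq=F^{-1}\sigma_3F,\qquad\partial_xF=\begin{pmatrix}0&q\\\sigma\bar q&0\end{pmatrix}F,\qquad F(0)=I.\tag{1.3}$$
When $q$ is a standard complex white noise, we read (1.3) in the Stratonovich sense. Then $\mathcal Hq$ is a Brownian motion on $\mathcal M$.

It remains to say what a solution with such data is. Write $\lambda=a+ib$. For continuous $S:\mathbb R\to\mathcal M$, define
$$\partial_xE_S=\tfrac{i\lambda}2SE_S,\qquad E_S(0;\lambda)=I,\qquad T_S(x;\lambda)=F(x)E_S(x;\lambda),$$
where $F(x)\in\mathcal G$ satisfies $S=F^{-1}\sigma_3F$. The choice of $F$ affects none of the norms below.

Let $\mathcal N(\psi)=|\psi_2|^2-|\psi_1|^2$. If $\sigma=1$ and $b>0$, then $\partial_x\mathcal N(E_S\psi)=b|T_S\psi|^2$. By limit-point Weyl theory, there are unique lines $\mathbb C\psi_\pm(\lambda)$ with $\mp\mathcal N(E_S(x;\lambda)\psi_\pm)\ge0$ for all $x$. These *Weyl lines* depend holomorphically on $\lambda$. Finally, set
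$$\nu(\lambda)=2a\quad\text{for (NLS)},\qquad\nu(\lambda)=(|b|+\sigma\mu)^2-3a^2\quad\text{for (mKdV)}.$$
Here $\mu$ is the intensity of the data at infinite frequency: $\mu=0$ for Schwartz data and $\mu=1$ for white noise.

**Definition 1.1.** Let $S_0,S_t:\mathbb R\to\mathcal M$ be continuous. We call $S_t$ a *solution at time $t$* with data $S_0$ if there is an entire $U:\mathbb C\to SL_2(\mathbb C)$, with $U(0)=I$ and $U(\mathbb R)\subset\mathcal G$, such that for some $\beta<1$ and almost every $x$,
$$\log\big\|E_{S_t}(x;\lambda)\,U(\lambda)\,T_{S_0}\big(x-t\nu(\lambda);\lambda\big)^{-1}\big\|\lesssim_x\langle\lambda\rangle^\beta.\tag{1.4}$$
If $\sigma=1$, we also require that $U$ map the Weyl lines of $S_0$ to those of $S_t$.

This is the zero-curvature formulation, integrated in time. Indeed, let $q$ be a Schwartz solution, and let $G(t,x;\lambda)$ solve its Lax pair with $G(0,0;\lambda)=I$. For $b\ge0$ and large $|\lambda|$, the Jost solutions give
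$$G(t,x;\lambda)=\Psi(t,x)\,e^{i(\lambda x-t\omega(\lambda))\sigma_3/2}\,\Psi(0,0)^{-1},$$
with $\Psi^{\pm1}$ bounded uniformly in $x$ and $\lambda$. Here $\omega=\lambda^2$ for (NLS) and $\omega=-\lambda^3$ for (mKdV), so that $\operatorname{Im}\omega=b\nu$. Taking $S_t=G^{-1}\sigma_3G|_{\lambda=0}$ and $U=G(t,0;0)^{-1}G(t,0;\lambda)$, the left side of (1.4) is bounded. Together with Theorem 1.4 below, this shows that the definition selects the classical solution for Schwartz data. From now on $\mu=1$.

The main result is the following.

**Theorem 1.2.** *Let $\sigma=\pm1$, let $q$ be a white noise on $\mathbb R$, and let $t\in\mathbb R$. For each of (NLS) and (mKdV), there is almost surely exactly one solution $\Phi_t\mathcal Hq$ at time $t$ with data $\mathcal Hq$.*

*Let $u$ solve (AL) with data (1.1), and let $\theta_1,\dots,\theta_k$ be distinct modulo $2\pi$. There are independent white noises $q_1,\dots,q_k$ such that, as $h\to0$,*
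$$\phi^h_{\theta_j}(0)\to q_j\ \text{ in }H^{-1}_{\rm loc}\qquad\text{and}\qquad S^h_{\theta_j}(t)\to\Phi_t\mathcal Hq_j\ \text{ in }L^1_{\rm loc}.$$
*The convergence is in law, jointly in $j$ and over any finite set of times. The map $\Phi_t$ is that of (mKdV) if $\cos\theta_j=0$, and that of (NLS) otherwise.*

The next statement returns to the original variables. We write $[q]$ for the class of $q$ modulo constant phases.

**Corollary 1.3.** *Let $S_t=\Phi_t\mathcal Hq$.*

1. *On an enlarged probability space, $S_t=\Omega^{-1}(\mathcal Hq_t)\Omega$ for a white noise $q_t$ and a random $\Omega\in\mathcal G$. The class $[q_t]$ is a function of $q$. If $w_n$ is exponential, then $[\phi^h_{\theta_j}(t)]\to[(q_j)_t]$, jointly with the limits in Theorem 1.2.*
2. *For all $s,t$, almost surely $S_{s+t}$ is the solution at time $t$ with data $S_s$.*
3. *In the (NLS) case, $S$ solves the Landau–Lifshitz equation $\partial_tS=\frac i2[S,\partial_x^2S]$ in the sense that, for $\varphi\in C_c^\infty(\mathbb R)$,*
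$$\int\varphi\,(S_t-S_0)\,dx=-\frac i2\int_0^t\!\!\int\varphi'(x)\,[S_s(x),d_xS_s(x)]\,ds\quad\text{almost surely}.$$
*The inner integral is the limit in probability of its left-endpoint Riemann sums.*

For amplitudes that are not exponential, we prove convergence of the spin fields but make no claim about the linear envelopes $\phi^h_\theta(t)$. The (mKdV) limit is identified through Definition 1.1 only.

White noise lies outside the sharp well-posedness theory of Harrop-Griffiths, Killip, and Visan [8] in both regularity and decay. For KdV on the line, white noise dynamics were constructed by Killip, Murphy, and Visan [14]. Deya [6] recently constructed them for the Wick-ordered defocusing (NLS) on the circle, as the limit of Galerkin approximations. His proof also uses a Liouville principle for entire functions. Both [14] and [6] work with approximations that preserve the measure. Kotani, Wang, Xu, and Zhang [18] treat (NLS) without decay, but with several derivatives. The time $h^{-2}$ is also the kinetic time for waves of amplitude $h^{1/2}$; see [21] for one-dimensional results at shorter times.

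### 1.1. Outline of the proof

As in [16], the argument proceeds by compactness and uniqueness. The conserved quantities of (AL) give no useful local norm here, so we seek compactness of the holonomy as an entire function of $\lambda$, where $\zeta=\theta+h\lambda$.

Waves with spectral parameter $\lambda$ should reach $(t,x)$ from an explicit point $D(\lambda)\approx x-t\nu(\lambda)$. In Section 3 we prove that the holonomy from $(0,D(\lambda))$ to $(t,x)$ has log-norm $O(\langle\lambda\rangle^\beta)$, uniformly in $h$. The reason is that this log-norm is almost subharmonic, with errors controlled by the initial data. Section 4 deduces precompactness. Section 5 identifies the limit points by means of the Liouville theorem in Appendix A, which also yields the following deterministic result.

**Theorem 1.4.** *For every continuous $S_0:\mathbb R\to\mathcal M$ and every $t$, there is at most one pair $(S_t,U)$ as in Definition 1.1.*

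Several ingredients have antecedents. Characterizing a flow by growth in the spectral parameter is the Baker–Akhiezer method [19], and the action of entire matrices on Weyl functions is central to [18, 20]. Subharmonicity of cocycle norms goes back to Herman [10]. Lemma 3.2 adapts an identity from Kotani theory [17]. The function $D$ encodes the effective velocity of soliton gas theory [7], which Aggarwal [2] and Aggarwal–Nicoletti [3] justified for the Toda lattice by tracking quasiparticles.

## 2. Preliminaries

Throughout, $h$ is sufficiently small, $\zeta=\theta+h\lambda$, and $\eta=\operatorname{Im}\zeta=hb$. We set $\varepsilon=1/100$, and $\Lambda$ is a large absolute constant chosen in Section 3. Implicit constants are independent of $h$. They may depend on $\Lambda,\theta,t,x$ and the law of $w_n$. We write $\mathbb D(\lambda,\varrho)$ for a disc and $\operatorname{avg}$ for the area mean.

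For $X\in SL_2(\mathbb C)$ we have $\|X^{-1}\|=\|X\|\ge1$. The quantity $d_{ij}=\log\|X_iX_j^{-1}\|$ is half a distance in hyperbolic three-space. It therefore obeys the triangle inequality and the four-point inequality [5, Ch. III.H]
$$d_{12}+d_{34}\le\max(d_{13}+d_{24},\,d_{14}+d_{23})+C.\tag{2.1}$$
If $X(\lambda)$ is entire and $\mathcal G$-valued on $\mathbb R$, then $\log\|X\|$ is subharmonic and even in $b$.

With $Z=\operatorname{diag}(z,z^{-1})$, we have
$$L_n=Z^{1/2}\Theta_nZ^{1/2},\qquad\Theta_n=\rho_n^{-1}(I+Q_n)\in\mathcal G,\qquad Q_n=\begin{pmatrix}0&u_n\\v_n&0\end{pmatrix}.\tag{2.2}$$
Hence $\log\|L_n\|\le|\eta|/2$ if $\sigma=-1$. If $\sigma=1$ and $\eta\ge0$, then $L_n$ does not decrease $\mathcal N$, and
$$\mathcal N(L_n\psi)\ge\mathcal N(\psi)+\tfrac\eta2|\psi|^2\qquad\text{whenever }\mathcal N(\psi)\ge0.\tag{2.3}$$

We will use Floquet solutions in two regimes:

- (a) $\eta\ge1$ and $|z|\max_n|u_n|\le1/10$;
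- (b) $\sigma=1$ and $\eta>0$.

On vectors $(m,1)^t$, the matrix $L_n$ acts by $m\mapsto z(zm+u_n)/(1+zv_nm)$. This maps the disc $|m|\le\frac12$ strictly into itself in regime (a), and the disc $|m|\le1$ strictly into itself in regime (b). The same is true of $L_n^{-1}$ acting on vectors $(1,m)^t$. Taking fixed points over one period, we obtain holomorphic matrices
$$\Psi_n=[\psi_{+,n},\psi_{-,n}]=\begin{pmatrix}1&m^-_n\\m^+_n&1\end{pmatrix}$$
for which $\Psi_{n+1}^{-1}L_n\Psi_n$ is diagonal. Moreover, $m^\pm_n=O(|z|)$ as $z\to0$. The columns span the eigenlines of the monodromy matrix, whose eigenvalues are distinct. Time evolution conjugates the monodromy, so it also transports these two lines, as long as the regime persists.

Let $T(y,y';\lambda)$ be the transfer matrix of the *initial data* from site $\lfloor y'/h\rfloor$ to site $\lfloor y/h\rfloor$. Put
$$\ell(y,y';\lambda)=\log\|T(y,y';\lambda)\|,\qquad\gamma_*(b)=\tfrac12(|b|+\sigma).$$

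**Proposition 2.1** (Growth of transfer matrices). *There is an even convex function $\gamma=\gamma_h$ with $0\le\gamma\le\frac12(|b|+1)$ and the following properties on $|b|\le2\Lambda/h$. We have $|\gamma-\gamma_*|\lesssim\langle b\rangle^{-300}$, and $\gamma=\gamma_*$ if $\sigma=1$. For $|y|,|y'|\le Nh/3$,*
$$\big|\ell(y,y';\lambda)-|y-y'|\gamma(b)\big|\le\mathcal E(\lambda)\,(1+|y|+|y'|)^\varepsilon\big(1+|y-y'|^{1/2}\langle b\rangle^{-1/4}\big),\tag{2.4}$$
*where $\mathcal E\ge1$ and $\mathbb E\,\mathcal E(\lambda)^{1000}\lesssim\langle b\rangle^2$.*

*Proof.* We may assume that $b\ge0$ and that the data are i.i.d. on $\mathbb Z$. Write $T_n=L_{n-1}\cdots L_0$, $\ell_n=\log\|T_n\|$, and $l=nh$. Let $\|\cdot\|_p$ be the norm of $L^p(\mathbb P)$ for a fixed $p\ge2$.

By subadditivity, $\gamma=\lim\mathbb E\ell_n/(nh)$ exists. The law of the data is invariant under $u_n\mapsto e^{in\vartheta}u_n$, so the subharmonic function $\mathbb E\ell_n$ depends only on $b$. Thus it is convex, and so is $\gamma$.

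*Step 1: Short blocks.* Suppose $mh\langle b\rangle\lesssim1$. Then $Z^{-m}T_m$ is a product of independent matrices $I+X_j=Z^{-j-1}L_jZ^j$, with $\|X_j\|_p\lesssim\sqrt h$ and $\|\mathbb EX_j\|\lesssim h$. The Burkholder and Gronwall inequalities give
$$\Big\|\max_{k\le m}\|Z^{-k}T_k-I\|\Big\|_p\lesssim\sqrt{mh},\qquad\Big\|Z^{-m}T_m-I-\sum X_j\Big\|_p\lesssim mh.\tag{2.5}$$

*Step 2: The defocusing case.* For either sign, put $s_j=(T_j)_{12}/(T_j)_{22}$. Then
$$\log|(T_n)_{22}|=l\gamma_*+\frac{\sigma h}2\sum_{j<n}(w_j-1)+\sum_{j<n}\log|1+zv_js_j|.\tag{2.6}$$
For $0\le\varrho\le1$ and uniform $\vartheta$, the variable $\log|1+\varrho e^{i\vartheta}|$ has mean zero and $L^p$ norm $O(\varrho)$.

Let $\sigma=1$. Applying (2.3) to $T_n$ and its transpose shows that $|(T_n)_{22}|$ dominates $1$ and both off-diagonal entries. Thus $|s_j|\le1$ and $\|T_n\|\simeq|(T_n)_{22}|$. Both sums in (2.6) are martingales, so $\gamma=\gamma_*$ and
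$$\|\ell_n-l\gamma\|_p\lesssim\langle b\rangle\langle l\rangle^{1/2}.\tag{2.7}$$

*Step 3: The focusing case.* Here $\gamma\le b/2$, and we claim that (2.7) holds again. For adjacent transfer matrices $T',T''$, consider the defect
$$\mathfrak D=\log\|T''\|+\log\|T'\|-\log\|T''T'\|\ge0.$$
We first show that $\mathbb P(\mathfrak D>Ck)\lesssim e^{-ck}$ for integers $k\ge C\langle b\rangle$.

Let $m=\lceil1/(kh)\rceil$. Any product over at most $km$ sites has log-norm $O(k)$. We may therefore assume that $T''=T'''W_k\cdots W_1$, with each block $W_j$ covering $m$ sites. The singular value decomposition gives unit vectors $\xi,\xi'$, depending only on $T'''$ and $T'$, with
$$\|T''T'\|\ge\|T'''\|\,\|T'\|\,|\xi^tW_k\cdots W_1\xi'|.$$

Each block $W$ has norm $O(1)$. By (2.5), $W_{12}W_{21}$ has mean $-mh+O((mh)^{3/2})$ and $L^2$ norm $O(mh)$. The Paley–Zygmund and Chebyshev inequalities show that $mh/4\le|W_{12}W_{21}|\le\frac12$ with probability at least $c$. Call such a block good. Since $\det W=1$, all entries of a good block have modulus between $c/k$ and $C$.

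Outside an event of probability $e^{-ck}$, some block is good. Rotate all phases in the first good block by an independent uniform angle $\vartheta$. This preserves the law of the data. It turns $\xi^tW_k\cdots W_1\xi'$ into a factor of size $e^{O(k)}$ times
$$\chi_1\chi_1'W_{11}+\chi_2\chi_2'W_{22}+e^{i\vartheta}\chi_1\chi_2'W_{12}+e^{-i\vartheta}\chi_2\chi_1'W_{21},$$
where $\chi,\chi'$ are unit vectors.

One coefficient of this trigonometric polynomial has modulus $\gtrsim k^{-3}$. Indeed, if $|\chi_1\chi_2'|$ and $|\chi_2\chi_1'|$ are both at most $k^{-2}$, then one of $|\chi_1\chi_1'|,|\chi_2\chi_2'|$ exceeds $\frac12$ and the other is $O(k^{-4})$. The polynomial is therefore smaller than $k^{-3}e^{-k}$ with probability $O(e^{-k/2})$. This proves the tail bound, and so $\|\mathfrak D\|_p\lesssim\langle b\rangle$.

It follows that $|\mathbb E\ell_{2n}-2\mathbb E\ell_n|\lesssim\langle b\rangle$, and hence $|\mathbb E\ell_n-l\gamma|\lesssim\langle b\rangle$. Next, assemble $T_n$ from blocks of $\lceil1/h\rceil$ sites along a binary tree. The defects at level $j$ are independent, and there are $O(\langle l\rangle2^{-j})$ of them. Summing their fluctuations over $j$, together with those of the blocks, gives (2.7).

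*Step 4: Large $b$, either sign.* Divide the sites into blocks of $\lceil2/\eta\rceil$ sites. By (2.5) with a large exponent, the maximum appearing there is at most $b^{-1/4}$ on every block, outside an event of probability $O_k(\langle l\rangle b^{-k})$. Here $k$ is any fixed number.

On the good event $|u_j|\le1$, and the first $j$ sites of a block act on $|s|\le1$ by $s\mapsto z^{2j}(s+O(b^{-1/4}))$. Over a full block, $|z|^{2j}\le e^{-2}$. By induction, $|s_j|\le Cb^{-1/4}$ for all $j$ and $|(T_n)_{22}|\gtrsim1$. The same argument for rows gives $\|T_n\|\simeq|(T_n)_{22}|$.

Insert the indicator of $\{|s_j|\le Cb^{-1/4},\ |u_j|\le1\}$ in each term of the last sum in (2.6). This produces a martingale with increments of $L^p$ norm $O(\sqrt h\,b^{-1/4})$. On the bad event we use $\|\ell_n\|_{2p}\lesssim1+lb$, which follows from (2.5). Altogether,
$$\|\ell_n-l\gamma_*\|_p\lesssim1+l^{1/2}b^{-1/4}+\langle l\rangle^2b^{-1000}.\tag{2.8}$$

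*Step 5: Conclusion.* Comparing (2.7) and (2.8) at $l\simeq b^{602}$ gives the bound on $\gamma-\gamma_*$. Now use (2.7) when $b\lesssim1$ or $\langle b\rangle^{250}\le\langle l\rangle$, and use (2.8) otherwise. This yields
$$\|\ell_n-l\gamma\|_p\lesssim\langle l\rangle^{\varepsilon/2}\big(1+l^{1/2}\langle b\rangle^{-1/4}\big).$$
Take $p=1000$ and sum the $p$-th powers of the normalized errors over $y,y'\in\langle b\rangle^{-1}\mathbb Z$, with weight $(1+|y|+|y'|)^{-5}$. The sum has mean $O(\langle b\rangle^2)$. Points between grid points are handled by (2.5) and the triangle inequality. This proves (2.4). ∎

In the focusing case, the holonomy is unitary on the real axis. The following lemma replaces that fact in the defocusing case. We write $da$ for length measure on the real axis.

**Lemma 2.2.** *Let $B$ be even in $b$ and harmonic on $\mathbb D(0,16)\cap\{b>0\}$. Assume that $|B|\le P$ for $b>\delta$, where $0\le\delta\le\frac12$. On $\mathbb D=\mathbb D(0,1)$, let $g_\pm$ be subharmonic, and let $s_\pm$ satisfy $0\le s_\pm\le P$ and $\Delta s_\pm\ge\kappa\,da$ with $\kappa\ge0$. Suppose*
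$$\int_{\mathbb D}(|B|-P)_++\sum_\pm\int_{\mathbb D}\big|g_\pm-|B\mp s_\pm|\big|\le E.$$
*Then $|B|\le P-c\kappa+C(E+\delta P)$ on $\mathbb D(0,8)\cap\{b\ge1\}$, with absolute constants $c,C>0$.*

*Proof.* Let $\lambda_1$ be a point of this set. By symmetry we may assume $B(\lambda_1)\ge0$. The function $P-B$ is nonnegative and harmonic on the upper half of $\mathbb D(i\delta,15)$. Map this half-disc conformally onto a disc; the map is bi-Lipschitz away from the corners. The area mean value property and Harnack's inequality give $\int_{\mathbb D\cap\{b>\delta\}}(P-B)\lesssim P-B(\lambda_1)$. Hence
$$\int_{\mathbb D}|P-B|\lesssim P-B(\lambda_1)+E+\delta P.$$
Since $s_+\le P$, we have $\big||B-s_+|-(P-s_+)\big|\le|P-B|$. For a fixed bump function $\chi\ge0$ with $\chi(0)=1$, it follows that
$$0\le\int g_+\Delta\chi\le-c\kappa+C\big(P-B(\lambda_1)+E+\delta P\big).\qquad∎$$

## 3. Uniform boundedness of the holonomy

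Fix $\theta,t,x$. Write $n=n(t,x)$ and $G(\lambda)=G_n(\tau;\theta+h\lambda)$. Define
$$D(\lambda)=hn-2h\tau e^{-\sigma h}\sin(\theta+ha)\,\frac{\sinh(2h\gamma_*(b))}{2h\gamma_*(b)}.$$
The function $D\gamma_*$ is harmonic for $b>0$, and $D(\lambda)\to x-t\nu(\lambda)$ as $h\to0$. By (1.2), we have $h^2|\tau\cos\theta|+h^3|\tau|\lesssim1$. Thus for $0<|b|\le2\Lambda/h$,
$$|D|\lesssim\min(\langle\lambda\rangle^2,h^{-2}),\qquad|\nabla D|\lesssim\langle\lambda\rangle,\qquad|\partial_bD|\lesssim\langle b\rangle,\qquad|\Delta D|\lesssim1.\tag{3.1}$$
Let
$$g_y(\lambda)=\log\|G(\lambda)T(0,y;\lambda)\|,\qquad\Xi(\lambda)=g_{D(\lambda)}(\lambda).$$
Each $g_y$ is subharmonic. The function $\Xi$ is nonnegative, locally bounded, even in $b$, and $2\pi/h$-periodic in $a$.

**Proposition 3.1.** *Let $\beta=1-\varepsilon+\varepsilon^2$. The random variables $\sup_{|b|\le1/h}\langle\lambda\rangle^{-\beta}\,\Xi(\lambda)$ are tight as $h\to0$.*

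In the defocusing case we need to know that the Floquet lines are separated. Let $\mathfrak d=-\sum_\pm\log(1-|m^\pm|)$, so that $\|\Psi\|\le2$ and $|\det\Psi|\ge e^{-\mathfrak d}$. A subscript $y$ refers to site $\lfloor y/h\rfloor$ at time zero. A subscript $*$ on $\Psi$ or $\mathfrak d$ refers to site $n$ at time $\tau$.

**Lemma 3.2.** *Let $\sigma=1$. Then $\mathfrak d_*(i)$ is tight as $h\to0$. For $0<b\le20$ and $|y|\le Nh/4$,*
$$\mathfrak d_*(\lambda)+\mathfrak d_y(\lambda)\lesssim\mathfrak d_*(i)+\log\langle\lambda\rangle+|\log b|+\mathcal E(\lambda)\langle y\rangle^\varepsilon.$$

*Proof.* We treat $m^-$; the argument for $m^+$ is symmetric. Take $\lambda=i$ and apply (2.3) along one period at time $\tau$. This shows that
$$\sum_k\log\Big(1+\frac h{2(1-|m_k^-|^2)}\Big)$$
is at most twice the logarithm of the spectral radius of the monodromy. That radius is conserved, and its logarithm has mean $O(Nh)$ by (2.7). By translation invariance, each summand has mean $O(h)$. Markov's inequality now gives
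$$\limsup_{h\to0}\mathbb P\big(1-|m^-_n|^2<\delta\big)\lesssim\delta.$$
This proves tightness. The bound on $\mathfrak d_*(\lambda)$ follows from the Schwarz–Pick lemma.

At time zero, sum (2.3) over the unit interval preceding $y$. This gives
$$1-|m^-_y|^2\gtrsim b\exp\Big(-2\max_{|y'-y|\le1}\ell(y',y;\lambda)\Big).$$
The bound on $\mathfrak d_y$ then follows from (2.4). ∎

*Proof of Proposition 3.1.* We work on the event $\max|u_k(0)|\le1/10$, whose probability tends to one. Define
$$K=1+\Big(\int_{|b|\le2\Lambda/h}\mathcal E^{1000}\langle\lambda\rangle^{-5}\,da\,db\Big)^{1/1000},$$
and add $\mathfrak d_*(i)$ to $K$ if $\sigma=1$. Then $K$ is tight.

We compare $\Xi$ with the barrier
$$\mathcal B=H^{1-\varepsilon}\big(Y^\varepsilon+(Y-\gamma)^\varepsilon\big),\qquad Y=|b|+b_*,\qquad H=\operatorname{Re}\big[(Y-ia)^{1-\varepsilon}\big],$$
where $b_*$ is a large absolute constant chosen below. We have $|\nabla\log H|\le(1-\varepsilon)/Y$, $Y/2\le Y-\gamma\le Y$, and $|\gamma'|\le\frac12$. Hence, with absolute constants,
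$$\mathcal B\simeq|Y-ia|^{(1-\varepsilon)^2}Y^\varepsilon,\qquad|\nabla\log\mathcal B|\le2/b_*.\tag{3.2}$$
In particular, $\langle\lambda\rangle^{0.98}\lesssim\mathcal B\lesssim\langle\lambda\rangle^\beta$. Since $H$ is harmonic for $b>0$, any positive $\tilde Y$ satisfies
$$\frac{\Delta(H^{1-\varepsilon}\tilde Y^\varepsilon)}{H^{1-\varepsilon}\tilde Y^\varepsilon}=\varepsilon\frac{\Delta\tilde Y}{\tilde Y}-\varepsilon(1-\varepsilon)\big|\nabla\log(H/\tilde Y)\big|^2.$$
Taking $\tilde Y=Y$ and $\tilde Y=Y-\gamma$, we obtain the inequality of measures
$$-\Delta\mathcal B\gtrsim\mathcal B\,\big(\langle b\rangle^{-2}+\langle b\rangle^{-1}\gamma''\big)\qquad\text{on }b>0.\tag{3.3}$$

Let $A=\sup_{|b|\le\Lambda/h}\Xi/\mathcal B$, which is finite. Suppose that $A\ge C_1K^3$ for a sufficiently large constant $C_1$. We will show that
$$\Xi(\lambda_0)\le A\mathcal B(\lambda_0)-1\qquad\text{for all }\lambda_0=a_0+ib_0\text{ with }0\le b_0\le\Lambda/h.\tag{3.4}$$
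Because $\Xi$ is bounded on this strip, (3.4) contradicts the definition of $A$. Hence $A\le C_1K^3$, which proves the proposition.

### 3.1. Approximate subharmonicity

Put $R=R_0+|\lambda_0|$ and $r=R^{-0.03}$, where $R_0$ is a large absolute constant. Consider discs in the strip $|b|\le2\Lambda/h$, centered within $O(1)$ of $\lambda_0$, with radius between $R^{-2}$ and $R/2$. On each of them, Hölder's inequality gives $\operatorname{avg}\mathcal E\lesssim KR^\varepsilon$.

Call a function *negligible* if it is $O(\mathcal ER^{0.77})$. Its mean on such a disc is $O(KR^{0.8})$. By (2.4), the difference $\ell(y,y')-|y-y'|\gamma$ is negligible whenever $|y|,|y'|\lesssim R^2$ and $|y-y'|\lesssim\langle b\rangle R$. Subharmonicity of $g_{D(\lambda_0)}$, the triangle inequality, and (3.1) therefore give
$$\Xi(\lambda_0)\le\operatorname{avg}_{\mathbb D(\lambda_0,R^{-2})}\Xi+CKR^{0.8}.\tag{3.5}$$

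Given $\varrho\lesssim\langle b_0\rangle$, let $y_-$ and $y_+$ be the infimum and supremum of $D$ on $\mathbb D(\lambda_0,\varrho)$. Then $y_+-y_-\lesssim\varrho R$. Define
$$f=\max_\pm\big[g_{y_\pm}\mp(y_\pm-D)\gamma\big].\tag{3.6}$$
On each disc used below, $\Xi-f$ is negligible. Indeed, the triangle inequality gives $g_{y_\pm}\le\Xi+\ell(D,y_\pm)$, while (2.1) gives
$$\Xi+\ell(y_-,y_+)\le\max_\pm\big[g_{y_\pm}+\ell(D,y_\mp)\big]+C.$$

### 3.2. The interior of the strip

First suppose $R^\varepsilon\le b_0\le\Lambda/(2h)$, and take $\varrho=b_0/4$. Replacing $\gamma$ by $\gamma_*$ changes $f$ by $O(1)$ and makes it subharmonic. By (3.3),
$$f-A\mathcal B-\kappa|\lambda-\lambda_0|^2\ \text{ is subharmonic on }\mathbb D(\lambda_0,\varrho),\qquad\text{with }\kappa\varrho^2\gtrsim AR^{0.9}.\tag{3.7}$$

Next suppose $2r\le b_0\le\min(R^\varepsilon,\Lambda/(2h))$, and take $\varrho=r$. By (3.1), both functions in (3.6) have Laplacian at least $-C(R^{0.97}\gamma''+\langle b\rangle)$. By (3.3), we have $-A\Delta\mathcal B\gtrsim A(R^{0.96}+R^{0.97}\gamma'')$. Thus (3.7) holds again, with $\kappa\simeq AR^{0.96}$.

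Disc means of a subharmonic function increase with the radius. Compare the radii $R^{-2}$ and $\varrho$ in (3.7). Using (3.5), the bound $\Xi\le A\mathcal B$, and the superharmonicity of $\mathcal B$, we find
$$\Xi(\lambda_0)-A\mathcal B(\lambda_0)\le CKR^{0.8}-cAR^{0.9}\le-1.$$

### 3.3. The top of the strip

Suppose $b_0\ge\Lambda/(2h)$. For $b\ge1/h$, the initial data are in regime (a). Let $\psi_\pm$ be their Floquet vectors at the origin, and consider the subharmonic function
$$\mathcal W=\max_\pm\big[\log|G\psi_\pm|\pm D\gamma_*\big].$$

We claim that $\mathcal W$ is bounded for each fixed $h$ and each sample. For small $z$, regime (a) holds at all times between $0$ and $\tau$. One step in space multiplies $\psi_\pm$ by $z^{\pm1}e^{O(1)}$. The logarithmic derivative of the multiplier in time is $\pm\frac i2z^{-2}+O(1)$. Hence, as $b\to\infty$,
$$\pm\log|G\psi_\pm|=-\tfrac12n\eta+\tfrac12\tau e^\eta\sin(\theta+ha)+O(1)=-D\gamma_*+O(1).$$
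This proves the claim. By the maximum principle and periodicity, $\mathcal W$ is bounded on $b\ge2/h$ by its maximum on the segment $b=2/h$, $|a|\le\pi/h$.

Write $T(0,y)\Psi_y=\Psi_0\operatorname{diag}(\varkappa,\varkappa')$. The matrices $\Psi^{\pm1}$ are bounded, so $|\varkappa\varkappa'|\simeq1$. Each backward step expands $\psi_+$ by a factor $\rho_k^{-1}|z^{-1}-u_km^+_{k+1}|>1$. Thus $\log|\varkappa|=\operatorname{sgn}(y)\,\ell(0,y)+O(1)$, and
$$g_y=\max_\pm\big[\log|G\psi_\pm|\pm\operatorname{sgn}(y)\,\ell(0,y)\big]+O(1).$$
By (2.4) and (3.1), it follows that $|\Xi-\mathcal W|\lesssim\mathcal Eh^{-0.77}$ for $1/h\le b\le2\Lambda/h$.

Apply (3.5) at the periodic translate of $\lambda_0$ with $|a|\le\pi/h$. Then apply the submean inequality for $\mathcal W$ on unit discs centered on the segment. With (3.2), this gives
$$\Xi(\lambda_0)\le C_2Ah^{-\beta}+CKh^{-0.8},\qquad\text{whereas}\qquad\mathcal B(\lambda_0)\ge c_2(\Lambda/h)^\beta.$$
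The constants $c_2,C_2$ are absolute once $h\le1/b_*$. Choosing $\Lambda$ with $c_2\Lambda^\beta\ge2C_2$ proves (3.4) in this case.

### 3.4. Near the real axis

Suppose finally that $b_0\le2r$. Put $P=e^{40r/b_*}A\mathcal B(\lambda_0)$. By (3.2), we have $\Xi\le P$ on $\mathbb D(a_0,18r)$ and $P\gtrsim AR^{0.98}$. It suffices to prove
$$\Xi(\lambda_0)\le(1-c_0r)P+CK(P^{0.6}+R^{0.94})\tag{3.8}$$
with an absolute constant $c_0>0$. Indeed, we may then fix $b_*$ so that $(1-c_0r)e^{40r/b_*}\le1-c_0r/2$. The errors are absorbed because $rP\gtrsim AR^{0.95}$ and $rP\gtrsim A^{0.4}P^{0.6}$.

*The focusing case.* The function $g_{D(\lambda_0)}$ is subharmonic and vanishes on $\mathbb R$. On $\mathbb D(a_0,18r)$ it is at most $P+Cr^2R$, since $\log\|L_k\|\le|\eta|/2$. In the upper half of this disc, the harmonic measure of the arc seen from $\lambda_0$ is less than $\frac12$. This gives (3.8).

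*The defocusing case.* Here $|u_k|<1$ at all times, so $M_k$ is bounded and $\Xi\lesssim h^{-3}$ on the strip. We may assume $P\lesssim h^{-3}$, since otherwise (3.4) is trivial. All positions below then satisfy $|y|\le Nh/4$.

For $b>0$, write
$$G\,T(0,y)\Psi_y=\Psi_*\operatorname{diag}(\varphi_y,\varphi'_y).$$
Then $\log|\varphi_y|$ is harmonic, and
$$g_y=\big|\log|\varphi_y|\big|+O(1+\mathfrak d_*+\mathfrak d_y).$$
For $y>y'$ we similarly have
$$\log|\varphi_y/\varphi_{y'}|=\ell(y',y)+O(1+\mathfrak d_y+\mathfrak d_{y'}).$$
The sign here is determined by the monotonicity of $\mathcal N$, which gives $|\varphi_y/\varphi_{y'}|^2\ge1-|m_y^+|^2$.

Let $y_0=D(\lambda_0)$. Define the harmonic function
$$B=\log|\varphi_{y_0}|+(D-y_0)\gamma,$$
and extend it evenly in $b$. On $\mathbb D(a_0,18r)$ we have $|D-y_0|\le CrR\le P/100$. By (2.4) and Lemma 3.2, on this disc
$$\big|g_y-|B+(y-D)\gamma|\big|\le\mathcal E'\qquad\text{for all }|y-y_0|\le P,\tag{3.9}$$
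where $\mathcal E'=C\big(\mathcal EP^{0.53}+K+\big|\log|b|\big|\big)$. The mean of $\mathcal E'$ is $O(KP^{0.6})$ on every subdisc of radius at least $R^{-2}$.

Taking $y=D(\lambda)$ in (3.9) gives $\big|\Xi-|B|\big|\le\mathcal E'$. By the mean value property,
$$|B|\le P':=P+CKP^{0.6}\le2P\qquad\text{on }\mathbb D(a_0,16r)\cap\{b>R^{-2}\}.$$

Next take $y=y_0\mp P/2$ in (3.9), and put $s_\pm=\big(P/2\pm(D-y_0)\big)\gamma$. On $\mathbb D(a_0,r)$ we have $0\le s_\pm\le P$. These functions are harmonic off the real axis. Since $\gamma=\frac12(|b|+1)$ has a corner there,
$$\Delta s_\pm=\big[P/2\pm(D-y_0)+O(1)\big]\,da\ge\tfrac13P\,da.$$
After rescaling by $r$, Lemma 2.2 applies with the bound $P'$, with $\kappa=rP/3$, and with $\delta=R^{-2}/r$. If $R_0$ is large, the term $C\delta P'$ is absorbed by $c\kappa$. Thus, for an absolute $c>0$,
$$|B|\le(1-cr)P+CKP^{0.6}\qquad\text{on }\mathbb D(a_0,8r)\cap\{b\ge r\}.\tag{3.10}$$

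Finally, use (3.6) with $\varrho=6r$. By (3.1), the function $f+C(rR|b|+|\lambda-\lambda_0|^2)$ is subharmonic. Together with (3.5), this gives
$$\Xi(\lambda_0)\le\operatorname{avg}_{\mathbb D(\lambda_0,6r)}\Xi+CKR^{0.94}.$$
The set in (3.10) covers at least a third of this disc, and there $\Xi\le|B|+\mathcal E'$. On the rest, $\Xi\le P$. This proves (3.8) and completes the proof of Proposition 3.1. ∎

## 4. Precompactness

Let $S_n=G_n^{-1}\sigma_3G_n|_{\zeta=\theta}$ and $\widehat G_n(\lambda)=G_n(\tau;\theta)^{-1}G_n(\tau;\theta+h\lambda)$. By (2.2),
$$\widehat G_{n+1}=e^{ih\lambda S_{n+1}/4}\,e^{ih\lambda S_n/4}\,\widehat G_n.\tag{4.1}$$
We write $\widehat G^h(t,x;\lambda)=\widehat G_{n(t,x)}(\lambda)$ and omit $\theta$ when it is fixed.

**Lemma 4.1** (The initial data). *The pair $(\phi^h(0),S^h(0))$ converges in law to $(q,\mathcal Hq)$, where $q$ is a white noise and the second component converges locally uniformly. Jointly with this, $\widehat G^h(0,x;\lambda)\to E_{\mathcal Hq}(x;\lambda)$ locally uniformly. The noises obtained at distinct frequencies are independent.*

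*Proof.* At $\zeta=\theta$ and $\tau=0$, the matrices $F_n=Z^{-n}G_n$ satisfy $F_{n+1}=(I+X_n)F_n$, with $X_n$ as in (2.5). The $X_n$ are i.i.d. By Donsker's theorem, their partial sums converge jointly with $\phi^h(0)$ to
$$\int_0^x\begin{pmatrix}0&q\\\sigma\bar q&0\end{pmatrix}+\frac{\sigma x}2I.$$
Stochastic difference equations driven by such random walks converge jointly to the corresponding Itô equation [13, Theorem 5.4]. That equation is the Itô form of (1.3). The statement about $\widehat G^h$ follows from (4.1).

For several frequencies, the central limit theorem gives a jointly Gaussian, rotation invariant limit. The cross covariances vanish because $h\sum\varphi(hk)e^{ik(\theta-\theta')}\to0$ for test functions $\varphi$ and $\theta\ne\theta'$ modulo $2\pi$. ∎

**Proposition 4.2.** *Fix $t$ and $x$. The matrices $G_{n(t,x)}(\tau;\theta)$ and the entire functions $\widehat G^h(t,x;\cdot)$ are tight. Let $(q,\widehat G)$ be any limit in law of $(\phi^h(0),\widehat G^h(t,x;\cdot))$. Then almost surely $\widehat G(0)=I$, $\widehat G(\mathbb R)\subset\mathcal G$, and*
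$$\log\big\|\widehat G(\lambda)\,T_{\mathcal Hq}(x-t\nu(\lambda);\lambda)^{-1}\big\|\lesssim\langle\lambda\rangle^\beta,\tag{4.2}$$
*with a random constant. If $\sigma=1$, the Weyl vectors $\psi_\pm$ of $\mathcal Hq$ satisfy*
$$\mp\mathcal N\big(\widehat G(\lambda)\psi_\pm(\lambda)\big)\ge0\qquad\text{for }b>0.\tag{4.3}$$

*Proof.* We have $\log\|G(\lambda)\|\le\Xi(\lambda)+\ell(0,D(\lambda);\lambda)$. The suprema of both terms over compact sets are tight, by Proposition 3.1 and Lemma 4.1. Montel's theorem gives the asserted tightness.

Adjoin the supremum in Proposition 3.1 to the list of random variables. If $\sigma=1$, also adjoin the bounded holomorphic functions $m_0^\pm$ at time zero. Pass to a further subsequence and to a Skorokhod representation. Since $D\to x-t\nu$, the bound of Proposition 3.1 becomes (4.2).

On the lattice, the holonomy transports the Floquet lines, and $\mathcal G$ preserves $\mathcal N$. Hence $\mp\mathcal N(\widehat G^h(s,y)\psi^h_\pm)\ge0$ for all $s,y$, where $\psi_\pm^h$ are the initial Floquet vectors at the origin. Taking $s=0$ identifies the limits of $\psi^h_\pm$ as the Weyl vectors of $\mathcal Hq$. Taking $(s,y)=(t,x)$ gives (4.3). ∎

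## 5. Convergence of the flows

*Proof of Theorem 1.2.* **Existence.** First take $w_n$ exponential, and put $\Omega^h=G_{n(t,0)}(\tau;\theta)$. By invariance,
$$\big(\phi^h(t),\ \Omega^hS^h(t)(\Omega^h)^{-1}\big)\quad\text{has the same law as}\quad\big(\phi^h(0),S^h(0)\big).\tag{5.1}$$
Lemma 4.1 and Proposition 4.2 show that, along a subsequence,
$$\big(\phi^h(0),\phi^h(t),\Omega^h,S^h(t),\widehat G^h(t,0)\big)\to(q,q_t,\Omega,S_t,U)\tag{5.2}$$
in law. Here $q_t$ is a white noise, $S_t=\Omega^{-1}(\mathcal Hq_t)\Omega$, and $S^h(t)$ converges locally uniformly.

By (4.1), $\widehat G^h(t,x)\to E_{S_t}(x)U$. Hence (1.4) holds almost surely for each fixed $x$. By Fubini's theorem, it holds almost surely for almost every $x$. If $\sigma=1$, then (4.3) at all rational $x$ shows that $U\psi_\pm$ span the Weyl lines of $S_t$.

Thus $S_t$ is a solution. By Theorem 1.4, two conditionally independent copies of $(S_t,U)$ given $q$ must agree. So $(S_t,U)$ is a measurable function of $q$, and it does not depend on the subsequence.

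**Convergence.** Now let the law of $w_n$ be arbitrary. Let $(q,(\widehat G(x))_{x\in\mathbb Q})$ be a joint subsequential limit as in Proposition 4.2. Let $(S_t,U)$ be the solution just constructed from this $q$. For rational $x$, put
$$V=\widehat G(x)\big(E_{S_t}(x)U\big)^{-1}.$$
By (4.2) and (1.4), we have $\log\|V\|\lesssim\langle\lambda\rangle^\beta$. If $\sigma=1$, then (4.3) gives the hypothesis of Proposition A.1 for the field $S_t(x+\cdot)$. Hence $V\equiv V(0)=I$.

All limit points therefore agree, and $\widehat G^h(t,x)\to E_{S_t}(x)U$ jointly with $\phi^h(0)$. Differentiate at $\lambda=0$ and use (4.1). The endpoint terms vanish by the tightness of $G_{n(t,x)}(\tau;\theta)$, so
$$\int_0^xS^h(t,y)\,dy\to\int_0^xS_t(y)\,dy\qquad\text{for all }x\in\mathbb Q.\tag{5.3}$$
In a Skorokhod representation, this holds almost surely.

The curvature of $\mathcal M$ upgrades (5.3) to strong convergence. For $S,S'\in\mathcal M$ at distance $d$, the quantity $\varpi(S,S')=\sigma(\frac12\operatorname{tr}SS'-1)$ equals $\cosh d-1$ or $1-\cos d$. It is affine in $S$, and $\|S-S'\|\lesssim\sqrt\varpi+\varpi$ for $S'$ in a compact set. For an interval $J$ with rational endpoints and $x_J\in J$, (5.3) gives
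$$\int_J\varpi\big(S^h(t,y),S_t(x_J)\big)\,dy\to\int_J\varpi\big(S_t(y),S_t(x_J)\big)\,dy.$$
By continuity of $S_t$, the right side is $o(|J|)$ as $|J|\to0$, locally uniformly. Summing over fine partitions proves convergence in $L^1_{\rm loc}$.

Each $S^h_{\theta_j}(t)$ thus converges jointly with $\phi^h_{\theta_j}(0)$ to a function of $q_j$. Together with Lemma 4.1, this determines the joint limit over finitely many frequencies and times. ∎

*Proof of Corollary 1.3.* Since $\Phi_t$ does not depend on the amplitudes, we take $w_n$ exponential throughout.

(1) In view of (5.2), it suffices to show that $S_t$ determines $[q_t]$. Define $\mathcal H$ as the almost sure limit of a fixed sequence of Wong–Zakai approximations. Then $\mathcal H(e^{i\alpha}q)$ is exactly the conjugate of $\mathcal Hq$ by $e^{i\alpha\sigma_3/2}$. Stochastic anti-development [11, Ch. 2] recovers $q$ from $\mathcal Hq$ almost surely. Consider the set of $q$ such that it recovers $e^{i\alpha}q$ for almost every $\alpha$. This set is phase invariant, it has full measure, and $\mathcal H$ is injective on it.

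If $q',q''$ lie in this set and $\mathcal Hq',\mathcal Hq''$ are conjugate under $\mathcal G$, then evaluation at $x=0$ shows that the conjugating matrix is diagonal. Hence $[q']=[q'']$.

(2) Conjugate $(S^h(s),S^h(s+t))$ by $G_{n(s,0)}(\tau(s);\theta)$. The result has the law of $(S^h(0),S^h(t))$, up to a shift by at most one site. Pass to the limit, and note that Definition 1.1 is invariant under simultaneous conjugation.

(3) Let $\Gamma_n=-2iG_n^{-1}\partial_\zeta G_n$ and $Y_n=(Z^{1/2}G_n)^{-1}Q_nZ^{1/2}G_n$, both at $\zeta=\theta$. Then $Y_n^2=\sigma|u_n|^2I$ and $S_nY_n=-Y_nS_n$. The Lax pair gives
$$\Gamma_{n+1}-\Gamma_n=\tfrac12(S_n+S_{n+1}),\qquad S_{n+1}=\rho_n^{-2}S_n(I+Y_n)^2,$$
$$\partial_\tau\Gamma_n=-2\sin\theta\,S_n+i\cos\theta\,(Y_n+Y_{n-1})-\sin\theta\,S_n(Y_n-Y_{n-1}).$$
Consequently $[S_n,S_{n+1}]=4\rho_n^{-2}Y_n$, and
$$\begin{aligned}c_hS_n+\partial_\tau\Gamma_n={}&i\cos\theta\,(Y_n+Y_{n-1})-\sin\theta\,(S_nY_n-S_{n-1}Y_{n-1})\\&+2\sigma\sin\theta\,(|u_{n-1}|^2-h)S_{n-1}+O(h^{3/2}).\end{aligned}$$
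Here and below, errors are measured in $L^p(\mathbb P)$ after conjugation by $\Omega^h$, using (5.1) and (2.5).

Put $x_n=h(n-c_h\tau)$ and $I_\varphi=\frac h2\sum\varphi(x_n+\frac h2)(S_n+S_{n+1})$. When summed against $\varphi'(x_n)$, the second and third terms above contribute $O(\sqrt h)$. For the second this follows by summation by parts, and for the third by Burkholder's inequality. Thus
$$\partial_tI_\varphi=-\frac i2\sum\varphi'(x_n)[S_n,S_{n+1}]+O(\sqrt h).\tag{5.4}$$
By (5.1) and the convergence of stochastic integrals [13], the sum converges at each time, jointly with $\phi^h(0)$, to the integral in the statement. That integral is a function of $q$. So the convergence holds in probability under any coupling in which $\phi^h(0)\to q$ almost surely.

It remains to integrate in time. We have $\|\partial_tI_\varphi\|\le\|\Omega^h\|^2\,\Upsilon$, where $\Upsilon$ denotes any process with moments bounded uniformly in $t$ and $h$. If $\sigma=-1$, then $\|\Omega^h\|=1$ and this gives uniform integrability.

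If $\sigma=1$, choose a test function $\chi\ge0$ equal to one near the origin, and put $\mathcal I=\operatorname{tr}(\sigma_3I_\chi)$. Since $\sigma_3S_n=G_n^*G_n$, we have $\|\Omega^h\|^2\le\mathcal I\,\Upsilon$. Hence $|\partial_t\log\mathcal I|\le\Upsilon$, and the supremum of $\mathcal I$ over a bounded time interval is tight. We obtain uniform integrability off an event of arbitrarily small probability. Integrating (5.4) proves (3). ∎

## Appendix A. Uniqueness

**Proposition A.1.** *Let $V:\mathbb C\to SL_2(\mathbb C)$ be entire, with $V(\mathbb R)\subset\mathcal G$ and $\log\|V\|\lesssim\langle\lambda\rangle^\beta$ for some $\beta<1$. If $\sigma=1$, assume also that the Weyl vectors $\psi_\pm$ of some continuous $S:\mathbb R\to\mathcal M$ satisfy $\mp\mathcal N(V\psi_\pm)\ge0$ for $b>0$. Then $V$ is constant.*

*Proof.* If $\sigma=-1$, the entries of $V$ have order less than one and are bounded on $\mathbb R$. They are constant by the Phragmén–Lindelöf and Liouville theorems.

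Let $\sigma=1$. After conjugation we may assume $S(0)=\sigma_3$. Let $\Psi(x;\lambda)$ be the matrix of Weyl vectors of $S(x+\cdot)$, normalized to have diagonal entries one. If $x_k\to0$ and $r_k\to\infty$, then $S(x_k+\cdot/r_k)\to\sigma_3$ locally uniformly. The inequalities defining the Weyl lines pass to the limit. Therefore
$$\Psi(x_k;r_k\lambda)\to I\qquad\text{locally uniformly in }b>0.\tag{A.1}$$

By hypothesis, $V\Psi(0)=\tilde\Psi\operatorname{diag}(\varphi,\varphi')$, where $\varphi,\varphi'$ are holomorphic and nonvanishing. The matrix $\tilde\Psi$ has diagonal entries one and off-diagonal entries of modulus at most one. Its determinant does not vanish, so it has positive real part. By Harnack's inequality, for large $r$,
$$1\lesssim|\varphi\varphi'(r\lambda)|\lesssim r\qquad\text{locally uniformly in }b>0.\tag{A.2}$$

Suppose $V$ is a polynomial of degree $d\ge1$. Its leading coefficient has the form $\left(\begin{smallmatrix}\alpha&\alpha'\\\bar\alpha'&\bar\alpha\end{smallmatrix}\right)$, so both of its columns are nonzero. By (A.1), $|\varphi\varphi'(ir)|\gtrsim r^{2d}$. This contradicts (A.2).

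Suppose instead that $V$ is transcendental, and let $P(r)=\max_{|\lambda|\le r}\log\|V\|$. Then $P(r)/\log r\to\infty$. Fix $\beta<\beta'<1$, and let $r_k$ maximize $r^{-\beta'}P(r)$ over $r\ge k$. Put $P_k=P(r_k)$. For $y\in\mathbb R$, put $x_k=2yP_k/r_k$, which tends to zero, and define
$$g^k_y(\lambda)=P_k^{-1}\log\big\|V(r_k\lambda)E_S(x_k;r_k\lambda)^{-1}\big\|.$$
These functions are nonnegative, subharmonic, and locally uniformly bounded. Moreover, $g_0^k\le\max(1,|\lambda|)^{\beta'}$.

By (A.1) and the differential equation, $E_S(x_k;r_k\lambda)$ multiplies the normalized Weyl vectors $\psi_\pm$ by factors of modulus $\exp(\mp ybP_k+o(P_k))$. With (A.2), this gives
$$g^k_y=|B_k+yb|+o(1),\qquad B_k(\lambda)=P_k^{-1}\log|\varphi(r_k\lambda)|,$$
locally uniformly in $b>0$. Along a subsequence, $B_k$ converges to a harmonic function $B$ with $|B|\le\max(1,|\lambda|)^{\beta'}$. Extend $B$ evenly. By dominated convergence, $\big|B+y|b|\big|$ agrees off the real axis with a subharmonic function on $\mathbb C$, for every $y$.

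Fix $a\in\mathbb R$ and $r>0$, and let $P=\sup_{\mathbb D(a,16r)}|B|$. Apply Lemma 2.2 at scale $r$, with $s_\pm=P|b|/r$ and $E=\delta=0$. It gives $|B|\le(1-c)P$ on $\mathbb D(a,8r)\cap\{b\ge r\}$. The submean inequality for $|B|$ on discs of radius $6r$ then gives
$$\sup_{\mathbb D(a,2r)}|B|\le(1-c/3)\sup_{\mathbb D(a,16r)}|B|.$$
Iterating this estimate shows that $B$ tends to zero at every real point. Its odd reflection is an entire harmonic function of sublinear growth, so $B\equiv0$.

Thus $g_0^k\to0$ in $L^1_{\rm loc}$, and so locally uniformly by the submean inequality. This contradicts $\max_{|\lambda|\le1}g_0^k=1$. ∎

*Proof of Theorem 1.4.* Let $(S_t,U)$ and $(S_t',U')$ be two solutions with the same data. For almost every $x$, the function
$$V=E_{S_t'}(x)U'\big(E_{S_t}(x)U\big)^{-1}$$
satisfies the growth hypothesis of Proposition A.1, by (1.4). If $\sigma=1$, it maps the Weyl lines of $S_t(x+\cdot)$ to those of $S_t'(x+\cdot)$. Hence $V\equiv V(0)=I$. By continuity, $E_{S_t'}(x)U'=E_{S_t}(x)U$ for all $x$. Setting $x=0$ gives $U'=U$, and differentiating in $x$ gives $S_t'=S_t$. ∎
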